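\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title{Totally ramified towers of number fields\\ with bounded root discriminant}
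\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an infinite extension of $\Q$ with bounded root discriminant can have infinite wild ramification. For every prime $p$ there is one which is unramified outside $p$ and totally ramified at $p$. In particular, infinitely many Galois $2$-extensions of $\Q$ unramified outside $2$ have root discriminant less than $2^{12}$.
\end{abstract}

\tableofcontents

\section*{Introduction}

The root discriminant of a number field $F$ is $\rd(F)=|d_F|^{1/[F:\Q]}$. For an infinite algebraic extension of $\Q$ it is defined as the supremum over the finite subextensions. Golod and Shafarevich \cite{GS} gave the first infinite extensions with bounded root discriminant, as class field towers. Martinet \cite{Mar} found examples with small root discriminant, and Hajir and Maire \cite{HM1} improved on them by allowing tame ramification. The tame ramification in such a tower can be infinite, since Labute \cite{Lab} found torsion free Galois groups of this kind. To our knowledge the smallest published bound is $78.427$, due to Hajir, Maire and Ramakrishna \cite{HMR2}.

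\medskip

Wild ramification behaves differently, because its contribution to the root discriminant is not bounded a priori. Over function fields this is no obstacle. The towers of Garcia and Stichtenoth \cite{GSt} are infinitely wildly ramified, and they are as good as the Drinfeld--Vl\u{a}du\c{t} bound permits. Over number fields the obvious candidates are $p$-adic Lie extensions, and they fail. By Sen's theorem \cite{Sen}, such an extension has unbounded root discriminant as soon as its inertia at a prime above $p$ is infinite.

\medskip

Hajir and Maire \cite{HM2} set up the natural framework for the problem. For a number field $K$ and a real number $\nu>0$, let $K^{(\nu)}$ be the maximal pro-$p$ extension of $K$ which is unramified at the finite primes outside $p$ and in which the upper ramification groups of index $>\nu$ vanish. It has bounded root discriminant. The difficulty is to show that it is large, because the Golod--Shafarevich inequality needs a bound on the number of relations. No such bound is available: the corresponding local groups can have infinitely many relations, by a theorem of Gordeev \cite{Gor}. One can avoid the difficulty by forcing the wild inertia groups to be finite. Hajir, Maire and Ramakrishna \cite{HMR1} obtain, for every $p$, a number field ramified only at $p$ with an infinite class field tower, and in such a tower the inertia groups are finite. We know of no published construction which answers the following two questions.

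\medskip

\emph{Can an extension of $\Q$ with bounded root discriminant be infinitely wildly ramified? Can $\Q(\zeta_p)^{(\nu)}$ be infinite when $p$ is regular?}

\medskip

The second question is a sharp form of the first. For regular $p$, every pro-$p$ extension of $\Q(\zeta_p)$ unramified outside $p$ is totally ramified at $p$, so no unramified or tame tower lies inside it. We answer both questions affirmatively.

\begin{thmintro}\label{intro1}
For every prime $p$ there is an infinite algebraic extension of $\Q$ with bounded root discriminant in which $p$ is totally ramified and all other primes are unramified.
\end{thmintro}

For regular primes the construction gives explicit bounds.

\begin{thmintro}\label{intro2}
\begin{itemize}
\item[(1)] There is an infinite Galois pro-$2$ extension of $\Q$, unramified at all odd primes and totally ramified at $2$, with root discriminant less than $2^{12}$.
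\item[(2)] For every regular prime $p\ge127$ there is an infinite Galois extension of $\Q$, pro-$p$ over $\Q(\zeta_p)$, unramified at all primes other than $p$ and totally ramified at $p$, with root discriminant less than $p^{1+11/\sqrt p}$.
\end{itemize}
\end{thmintro}

We refer to Corollary~\ref{cor:main} and Theorem~\ref{thm:explicit} for these statements. The general result is Theorem~\ref{thm:main}. It shows that $K^{(\nu)}$ is infinitely wildly ramified for large $\nu$ whenever $K$ has a complex place and its cyclotomic $\mu$-invariant vanishes. We do not treat totally real $K$. Our numerical bounds are much larger than the record quoted above; what is new is the type of ramification.

\medskip

We now describe the proof. We do not try to present the Galois group of $K^{(\nu)}$. Instead we map it to the unit group of a complete noncommutative $\F_p$-algebra which has few relations.

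Consider first a local field $k((1/x))$ of characteristic $p$. A polynomial $c(x)$ with coefficients in such an algebra defines a Galois representation through the Frobenius equation $\sigma(u)=c(x)u$. If $c(x)$ and $c(x)^{-1}$ are both polynomials of degree at most $a$, the ramification of this representation is bounded linearly in $a$, whatever the algebra is (Proposition~\ref{prop:charp}). This is a variant of the known ramification bounds for Frobenius modules of finite height, and we prove it by the method of Fontaine \cite{Fon} and Abrashkin \cite{Abr}; see also \cite{CL}. The point is that the condition on $c(x)^{-1}$ costs only $a\,[k:\F_p]$ relations.

Deligne's theorem on close local fields \cite{Del} transports these representations to $p$-adic fields with large ramification index. We then glue them to a representation of the global Galois group of a number field $F$, at the cost of $O([F:\Q])$ further relations. The resulting algebra is infinite dimensional as soon as $F$ has somewhat more than $\sqrt{[F:\Q]}$ independent characters which are ramified, but only slightly (Theorem~\ref{thm:criterion}). Such characters exist high up in the cyclotomic $\Z_p$-extension: by Tate's estimate for the different \cite{Tate}, a character from a lower layer becomes only slightly ramified over a higher one.

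\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and state the results that we use on ramification, on presentations of algebras, and on Galois groups with restricted ramification. Throughout, $p$ is a prime. All homomorphisms of profinite groups are continuous.

\medskip

A local field $E$ is a complete discretely valued field with finite residue field of characteristic $p$. We write $\Gamma_E$ for its absolute Galois group and $\Gamma_E^t$ for the ramification subgroups in the upper numbering of \cite[IV]{Ser}. Thus $\Gamma_E^0$ is the inertia group. A homomorphism defined on $\Gamma_E$ has \emph{depth} $\le\nu$ if it is trivial on $\Gamma_E^t$ for all $t>\nu$. We use the same term for Galois extensions of $E$.

For a finite Galois extension $E'/E$ with Herbrand function $\psi_{E'/E}$, one has
\begin{equation}\label{eq:herbrand}
\Gamma_{E'}^{\psi_{E'/E}(t)}=\Gamma_{E'}\cap\Gamma_E^t .
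\end{equation}
The functions $\psi$ compose in towers. If $E'/E$ is totally and tamely ramified of degree $n$, then $\Gamma_{E'}^{nt}=\Gamma_E^t$ for $t>0$. If $E'/E$ is cyclic and totally ramified of degree $p$ with break $l$, then
\begin{equation}\label{eq:psi}
\psi_{E'/E}(t)=\max\{t,\ l+p(t-l)\},
\end{equation}
and the different has exponent $(p-1)(l+1)$ in $E'$. See \cite[IV, V]{Ser}.

We need two standard facts on characters $\chi\colon\Gamma_E\to\F_p$; see \cite[III.2]{FV}. If $E/\Q_p$ is finite with ramification index $e$, then $\chi$ has depth $\le pe/(p-1)$. If $E=k((T))$ and $\chi$ has depth $\le a$ for an integer $a\ge0$, then there is $f\in k[1/T]$ of degree $\le a$ such that $\chi(g)=g(y)-y$, where $y^p-y=f$.

\begin{thm}[Fontaine {\cite[Prop.~1.5]{Fon}}; see also \cite{Yos}]\label{thm:fontaine}
Let $L/E$ be a finite Galois extension of local fields. Normalize the valuation by $\val(E^\times)=\Z$, and let $m>0$. Suppose that the following holds for every algebraic extension $E'/E$: if there is a homomorphism of $\cO_E$-algebras
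\[
\cO_L\longrightarrow\cO_{E'}/\{z:\val(z)\ge m\},
\]
then there is an $E$-embedding $L\to E'$. Then $L/E$ has depth $\le m$.
\end{thm}

In the numbering used here, Fontaine's conclusion is that the largest upper break is less than $m-1+1/e_{L/E}$. We only need the weaker form above.

\begin{thm}[Deligne \cite{Del}]\label{thm:deligne}
Let $F/\Q_p$ be finite, with ramification index $e$ and residue field $k$, and put $E=k((T))$. There is an isomorphism
\[
\Gamma_F/\Gamma_F^e\simeq\Gamma_E/\Gamma_E^e
\]
which preserves the upper ramification filtrations.
\end{thm}

This is the case $\cO_F/p\simeq k[T]/T^e$ of Deligne's theorem.

\medskip

Let $\cA=\F_p\langle\!\langle X_1,\dots,X_d\rangle\!\rangle$ be the algebra of noncommutative power series. We denote its maximal ideal by $\fm$, and we use the same letter for the image of $\fm$ in a quotient. Ideals of $\cA$ are closed and two-sided, so that $1+\fm$ is a pro-$p$ group in every nonzero quotient. We use the Golod--Shafarevich theorem in the following form.

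\begin{thm}[{\cite{GS}, \cite[\S2]{Ers}}]\label{thm:gs}
Let $J\subset\cA$ be generated by finitely or countably many elements $r_j\in\fm^{k_j}$ with $k_j\ge2$. If
\[
1-d\tau+\sum_j\tau^{k_j}<0
\]
for some $\tau\in(0,1)$, then $\cA/J$ is infinite dimensional.
\end{thm}

Now let $F$ be a number field. We say that an extension of $F$ is \emph{unramified outside $p$} if it is unramified at all finite primes not dividing $p$. We write $G(F)$ for the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $p$. It is a finitely presented pro-$p$ group \cite[VIII.3, X.7]{NSW}.

For a prime $w\mid p$ of $F$, let $e_w$ and $f_w$ be its absolute ramification index and residue degree. Put $\Gamma_w=\Gamma_{F_w}$, and let $I_w$ be its inertia subgroup. We fix an embedding of algebraic closures for each $w$, which gives a homomorphism $\Gamma_w\to G(F)$. The maximal pro-$p$ quotient of $\Gamma_w$ can be generated by $e_wf_w+2$ elements \cite[VII.5]{NSW}. A Galois extension of $F$ has depth $\le\nu$ if its completions at all $w\mid p$ do. As in the introduction, $F^{(\nu)}$ is the maximal pro-$p$ extension of $F$ which is unramified outside $p$ and has depth $\le\nu$.

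The following bound is as in \cite{HM2}.

\begin{lem}\label{lem:rd}
Put $e=\min_{w\mid p}e_w$. Then $\rd(F^{(\nu)})\le\rd(F)\,p^{(\nu+1)/e}$.
\end{lem}

\begin{proof}
Let $L/F$ be a finite Galois subextension, and let $D$ be its decomposition group at $w\mid p$. With the valuation normalized on $F_w$, the local different has valuation
\[
\int_{-1}^\infty\Bigl(1-\frac1{|D^t|}\Bigr)\,dt\le\nu+1 .
\]
Hence $\rd(L)\le\rd(F)\prod_{w\mid p}p^{(\nu+1)f_w/[F:\Q]}$. Finally, $\sum_wf_w\le[F:\Q]/e$.
\end{proof}

\section{Statement of the main results}\label{sec:results}

All our examples come from the following criterion, which is proved in Section~\ref{sec:criterion}.

\begin{thm}\label{thm:criterion}
Let $F$ be a number field, $v\mid p$ a prime of $F$, and $a\ge1$ an integer. Put $\nu=2pa/(p-1)$, and assume that $\nu<e_w$ for all $w\mid p$. Suppose that $G(F)$ has a pro-$p$ presentation with finitely many generators and $r$ relations, and put
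\[
R=r+[F:\Q]+\sum_{w\mid p}(2+af_w).
\]
Let $W\subset\Hom(G(F),\F_p)$ be a subspace of dimension $d$ such that
\begin{itemize}
\item[(1)] every $\chi\in W$ has depth $\le a$ at every $w\mid p$;
\item[(2)] every nonzero $\chi\in W$ is ramified at $v$;
\item[(3)] $d^2>4R$.
\end{itemize}
Then $F^{(\nu)}$ contains an infinite Galois extension $L$ of $F$ which is totally ramified at $v$ and in which infinitely many primes of $F$ split completely.
\end{thm}

For a number field $K$, let $K_n$ be the $n$-th layer of its cyclotomic $\Z_p$-extension. Recall that the Iwasawa invariant $\mu$ of this extension vanishes if and only if the $p$-rank of the class group of $K_n$ is bounded independently of $n$ \cite[\S13.3]{Was}. It vanishes when $K/\Q$ is abelian, by the theorem of Ferrero and Washington \cite{FW}. The next theorem is proved in Section~\ref{sec:main}.

\begin{thm}\label{thm:main}
Let $K$ be a number field with at least one complex place and with $\mu=0$, and let $\varepsilon>0$. Then there are an integer $n$ and an infinite Galois pro-$p$ extension $L/K_n$ such that
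\begin{itemize}
\item[(1)] $L/K_n$ is unramified outside $p$ and totally ramified at some prime above $p$;
\item[(2)] $\rd(L)\le(1+\varepsilon)\rd(K_n)$;
\item[(3)] infinitely many primes of $K_n$ split completely in $L$.
\end{itemize}
Moreover, for all sufficiently large $\nu$, the extension $K^{(\nu)}/K$ has infinite wild inertia at some prime above $p$.
\end{thm}

\begin{cor}\label{cor:main}
\begin{itemize}
\item[(1)] For every $p$ there is an infinite extension of $\Q$ with bounded root discriminant which is unramified outside $p$ and totally ramified at $p$.
\item[(2)] Let $K$ be a number field containing an imaginary abelian field, for instance $\Q(\zeta_p)$ with $p$ odd. For all sufficiently large $\nu$, the extension $K^{(\nu)}/K$ has infinite wild inertia at some prime above $p$.
\end{itemize}
\end{cor}

\begin{proof}
For (1), apply Theorem~\ref{thm:main} to $\Q(\zeta_p)$ if $p$ is odd and to $\Q(\zeta_4)$ if $p=2$. Each $K_n$ is then a cyclotomic field of $p$-power conductor, so it is unramified outside $p$ and totally ramified at $p$.

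For (2), let $K'\subset K$ be imaginary abelian. Choose $\nu'$ such that $K'^{(\nu')}/K'$ has infinite inertia at a prime above $p$. The extension $K\cdot K'^{(\nu')}/K$ is pro-$p$ and unramified outside $p$. It has finite depth, because each ramification subgroup of $\Gamma_{K'_{w'}}$ contains $\Gamma_{K_w}^t$ for $w\mid w'$ and large $t$. Since $K/K'$ is finite, it still has infinite inertia at some prime above $p$. This inertia group is pro-$p$, hence wild.
\end{proof}

For regular primes the criterion can be checked at a small level, and the extension can be taken Galois over $\Q$. The proof is also in Section~\ref{sec:main}.

\begin{thm}\label{thm:explicit}
Assume that we are in one of the following cases.
\begin{itemize}
\item[(1)] $p=2$, $F=\Q(\zeta_{4096})$ and $\nu=1616$.
\item[(2)] $p\ge127$ is regular, $F=\Q(\zeta_p)$ and $\nu=4kp/(p-1)$, where $k=5+\lceil\sqrt{4p+29}\,\rceil$.
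\end{itemize}
Then $F^{(\nu)}$ is an infinite Galois extension of $\Q$, unramified outside $p$ and totally ramified at $p$. Its root discriminant is less than $2^{12}$ in case $(1)$, and less than $p^{1+11/\sqrt p}$ in case $(2)$.
\end{thm}

\begin{rem}
In Theorem~\ref{thm:explicit}, every finite Galois subextension of $F^{(\nu)}/F$ has class number prime to $p$ \cite[Thm.~10.4]{Was}. So these fields have no nontrivial unramified Galois $p$-extension, let alone an infinite $p$-class field tower.
\end{rem}

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We first construct local representations of bounded depth in characteristic $p$, then transfer them to $p$-adic fields, and finally glue them.

\medskip

Let $E=k((T))$ be a local field, put $x=1/T$, and fix an algebraic closure $\overline E$ with separable closure $E^s\subset\overline E$. Let $B$ be a finite $\F_p$-algebra, not necessarily commutative, with a nilpotent ideal $\fn$ such that $B/\fn=\F_p$. Tensor products are over $\F_p$. Let $\sigma$ be the ring endomorphism $b\otimes z\mapsto b\otimes z^p$ of $B\otimes\overline E$. Its ring of fixed points is $B$.

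For $c\in1+\fn\otimes E$, the equation
\begin{equation}\label{eq:lang}
\sigma(u)=c\,u
\end{equation}
has a solution $u\in1+\fn\otimes E^s$. Indeed, solving it modulo successive powers of $\fn$ amounts to solving Artin--Schreier equations. If $u_1\in B\otimes\overline E$ is any invertible solution, then $u^{-1}u_1$ is fixed by $\sigma$, so it lies in $B^\times$. In particular
\[
\rho_u\colon\Gamma_E\longrightarrow1+\fn,\qquad\rho_u(g)=u^{-1}g(u),
\]
is well defined. It is a homomorphism, since $gh(u)=g(u\rho_u(h))=u\,\rho_u(g)\rho_u(h)$.

\begin{prop}\label{prop:charp}
Suppose that $c$ and $c^{-1}$ both lie in $B\otimes k[x]$ and have degree $\le a$ in $x$. Then $\rho_u$ has depth $\le2pa/(p-1)$.
\end{prop}

\begin{proof}
Put $E_1=k((S))$, where $S^{p-1}=T$. Since $E_1/E$ is totally and tamely ramified of degree $p-1$, it suffices to show that $\rho_u|_{\Gamma_{E_1}}$ has depth $\le2pa$. Fix an $\F_p$-basis of $B$. The kernel of $\rho_u|_{\Gamma_{E_1}}$ cuts out the field $L$ generated over $E_1$ by the coordinates of $u$.

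Normalize the valuation of $\overline E$ by $\val(S)=1$. For $y\in B\otimes\overline E$, let $\val(y)$ be the minimum of the valuations of its coordinates. Then
\[
\val(yy')\ge\val(y)+\val(y'),\qquad\val(\sigma(y))=p\val(y).
\]
By assumption $\val(c^{\pm1})\ge-(p-1)a$. The equations $\sigma(u)=cu$ and $\sigma(u^{-1})=u^{-1}c^{-1}$ therefore give $\val(u^{\pm1})\ge-a$. So the elements
\[
y=S^au,\qquad y'=S^au^{-1},\qquad C=S^{(p-1)a}c
\]
satisfy $y,y'\in B\otimes\cO_L$ and $C\in B\otimes\cO_{E_1}$. Moreover
\begin{equation}\label{eq:integral}
\sigma(y)=Cy,\qquad yy'=S^{2a},\qquad\val(C^{-1})\ge-2(p-1)a .
\end{equation}

We check the hypothesis of Theorem~\ref{thm:fontaine} for any $m>2pa$. Let $E'\subset\overline E$ be an extension of $E_1$, and let
\[
\eta\colon\cO_L\longrightarrow\cO_{E'}/\{z:\val(z)\ge m\}
\]
be a homomorphism of $\cO_{E_1}$-algebras. Lift $(1\otimes\eta)(y)$ and $(1\otimes\eta)(y')$ to elements $\tilde y$ and $\tilde y'$ of $B\otimes\cO_{E'}$. Their coordinates lie in a finite extension $E''\subset E'$ of $E_1$. Since $\eta$ commutes with $p$-th powers, \eqref{eq:integral} gives
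\[
\val(\delta)\ge m\quad\text{for }\delta=\sigma(\tilde y)-C\tilde y,
\qquad\qquad\val(\tilde y\tilde y'-S^{2a})\ge m .
\]

Put $m'=m-2(p-1)a$, so that $m'>2a$. Consider the map
\[
\Phi(z)=C^{-1}(\sigma(z)+\delta)
\]
on the complete set $Z=\{z\in B\otimes E'':\val(z)\ge m'\}$. We have $\val(\Phi(0))\ge m'$. For $z,z'\in Z$ we have
\begin{align*}
\val(\Phi(z)-\Phi(z'))&\ge p\val(z-z')-2(p-1)a\\
&\ge\val(z-z')+(p-1)(m'-2a).
\end{align*}
So $\Phi$ maps $Z$ to itself and is a contraction. Let $z$ be its fixed point, and put $y_1=\tilde y+z$. Then $\sigma(y_1)=Cy_1$ and $\val(y_1\tilde y'-S^{2a})>2a$. The latter inequality shows that $y_1\tilde y'$ is invertible. Hence $y_1$ is invertible in the finite dimensional algebra $B\otimes E''$.

Thus $u_1=S^{-a}y_1$ is an invertible solution of \eqref{eq:lang} with coordinates in $E''$. As $u\in u_1B^\times$, the coordinates of $u$ lie in $E''$, and so $L\subset E'$. By Theorem~\ref{thm:fontaine}, $L/E_1$ has depth $\le m$ for every $m>2pa$. This proves the proposition.
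\end{proof}

The next proposition is the key step. It extends any family of slightly ramified characters to a representation of bounded depth, using a number of relations which does not depend on the number of characters. Recall that $\cA=\F_p\langle\!\langle X_1,\dots,X_d\rangle\!\rangle$.

\begin{prop}\label{prop:local}
Let $F/\Q_p$ be finite, with ramification index $e$ and residue degree $f$. Let $a\ge1$ be an integer with $\nu=2pa/(p-1)<e$, and let $\chi_1,\dots,\chi_d\colon\Gamma_F\to\F_p$ be characters of depth $\le a$. Then there are an ideal $J\subset\cA$ generated by $af$ elements of $\fm^2$, and a homomorphism
\[
\rho\colon\Gamma_F\longrightarrow1+\fm\subset(\cA/J)^\times
\]
of depth $\le\nu$, such that
\begin{equation}\label{eq:linear}
\rho(g)\equiv1+\sum_{i=1}^d\chi_i(g)X_i\pmod{\fm^2}\qquad(g\in\Gamma_F).
\end{equation}
\end{prop}

\begin{proof}
Let $k$ be the residue field of $F$. Since $a<\nu<e$, homomorphisms of depth $\le a$ or $\le\nu$ are trivial on $\Gamma^e$. By Theorem~\ref{thm:deligne} we may therefore replace $F$ by $E=k((T))$. Then $\chi_i$ is the character of an equation $y^p-y=P_i(x)$, where $P_i\in k[x]$ has degree $\le a$. Put
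\[
c=1+\sum_{i=1}^dX_i\otimes P_i(x)=\sum_{j=0}^ac_jx^j\in(\cA\otimes k)[x].
\]
Here $c_0\in1+\fm\otimes k$, and $c_j\in\fm\otimes k$ for $j\ge1$.

Write $c^{-1}=\sum_{j\ge0}b_jx^j$ in $(\cA\otimes k)[[x]]$. Then $b_j\in\fm\otimes k$ for $j\ge1$, and
\begin{equation}\label{eq:recursion}
b_j=-c_0^{-1}(c_1b_{j-1}+\dots+c_ab_{j-a})\qquad(j>a).
\end{equation}
In particular $b_j\in\fm^2\otimes k$ for $j>a$. Let $J$ be generated by the components of $b_{a+1},\dots,b_{2a}$ with respect to an $\F_p$-basis of $k$. These are $af$ elements of $\fm^2$. By \eqref{eq:recursion}, all $b_j$ with $j>a$ vanish modulo $J$. So over $\cA/J$ the inverse of $c$ is a polynomial of degree $\le a$.

For $N\ge2$, put $B_N=\cA/(J+\fm^N)$. The solutions of \eqref{eq:lang} in $B_N\otimes E^s$ which are congruent to $1$ modulo $\fm$ form a nonempty finite set. We can thus choose solutions $u_N$ compatible with the reduction maps. The representations $\rho_{u_N}$ are then compatible, and each has depth $\le\nu$ by Proposition~\ref{prop:charp}. Let $\rho$ be their limit. Finally, $u_2=1+\sum_iX_i\otimes y_i$ with $y_i^p-y_i=P_i(x)$. This gives \eqref{eq:linear}.
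\end{proof}

We can now prove the criterion.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $G=G(F)$, and let $\chi_1,\dots,\chi_d$ be a basis of $W$. For each $w\mid p$, apply Proposition~\ref{prop:local} to the pullbacks of the $\chi_i$ to $\Gamma_w$. Let $A_1$ be the quotient of $\cA$ by the sum of the resulting ideals. It is defined by $\sum_waf_w$ elements of $\fm^2$. For each $w\mid p$ we obtain a homomorphism
\[
\rho_w\colon\Gamma_w\longrightarrow1+\fm\subset A_1^\times
\]
of depth $\le\nu$ which satisfies \eqref{eq:linear}. It factors through the maximal pro-$p$ quotient $D_w$ of $\Gamma_w$.

Let $\cF$ be a free pro-$p$ group on generators $g_1,\dots,g_s$, with a surjection $\cF\to G$ whose kernel is generated as a closed normal subgroup by $r$ elements. We regard the $\chi_i$ also as characters of $\cF$. By hypothesis (2), the map $(\chi_1,\dots,\chi_d)\colon I_v\to\F_p^d$ is surjective. So we can choose $h_j\in I_v$ with $\chi_i(h_j)=\chi_i(g_j)$ for all $i$. Define a homomorphism
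\[
\theta\colon\cF\longrightarrow1+\fm\subset A_1^\times,\qquad\theta(g_j)=\rho_v(h_j).
\]
Then
\begin{equation}\label{eq:theta}
\theta(g)\equiv1+\sum_i\chi_i(g)X_i\pmod{\fm^2}\qquad(g\in\cF),
\end{equation}
because both sides are homomorphisms modulo $\fm^2$ and they agree on the generators.

For each $w\mid p$, choose $e_wf_w+2$ generators of $D_w$. For each such generator $\gamma$, choose $\tilde\gamma\in\cF$ with the same image in $G$. Let $A_2$ be the quotient of $A_1$ by the following elements:
\begin{itemize}
\item[(a)] $\theta(g)-1$, where $g$ runs through the $r$ relators of $G$;
\item[(b)] $\theta(\tilde\gamma)-\rho_w(\gamma)$, where $w\mid p$ and $\gamma$ runs through the chosen generators of $D_w$.
\end{itemize}
They all lie in $\fm^2$, by \eqref{eq:linear} and \eqref{eq:theta}. Since $\sum_we_wf_w=[F:\Q]$, the algebra $A_2$ is a quotient of $\cA$ by $R$ elements of $\fm^2$. By (a), $\theta$ induces a homomorphism $\rho_2\colon G\to A_2^\times$. By (b), its pullback to $\Gamma_w$ is induced by $\rho_w$.

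Next we add split primes, by the device of \cite{HMR2}. Since $R\ge3$, hypothesis (3) gives $d\ge4$. Put $\tau=2/d$. Then
\[
1-d\tau+R\tau^2=\frac{4R}{d^2}-1<0 .
\]
Choose integers $k_j\ge2$, for $j\ge1$, such that $1-d\tau+R\tau^2+\sum_j\tau^{k_j}<0$. By Chebotarev's theorem there are distinct primes $\fq_j\nmid p$ of $F$ which split completely in the finite extension cut out by $\rho_2$ modulo $\fm^{k_j}$. Let $\varphi_j\in G$ be a Frobenius element at $\fq_j$, so that $\rho_2(\varphi_j)-1\in\fm^{k_j}$. Let $A$ be the quotient of $A_2$ by these elements. By Theorem~\ref{thm:gs}, $A$ is infinite dimensional.

Let $\rho\colon G\to A^\times$ be the induced homomorphism, and let $L/F$ be the extension cut out by its kernel. It is a pro-$p$ extension unramified outside $p$. It has depth $\le\nu$, because $\rho$ is induced by $\rho_w$ on each $\Gamma_w$. So $L\subset F^{(\nu)}$. All the $\fq_j$ split completely in $L$.

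The group $\rho(G)$ is topologically generated by the images of the elements $\theta(g_j)=\rho_v(h_j)$. These lie in the image of $I_v$. Hence $L/F$ is totally ramified at $v$.

It remains to show that $L/F$ is infinite. By \eqref{eq:theta} and the linear independence of the $\chi_i$, the elements $\rho(g)-1$ span $\fm/\fm^2$. So the $\F_p$-span of $\rho(G)$ is a dense subalgebra of $A$. If $\rho(G)$ were finite, $A$ would be finite dimensional, a contradiction.
\end{proof}

\begin{rem}
The proof bounds the number of relations of the algebra $A$, and not that of $\Gal(L/F)$ or $\Gal(F^{(\nu)}/F)$. This is why Gordeev's theorem is not an obstacle.
\end{rem}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:explicit}}\label{sec:main}

In this section we produce the characters required by Theorem~\ref{thm:criterion}. We begin with a local lemma.

\begin{lem}\label{lem:absorb}
Let $E_0/\Q_p$ be finite, and let $E_\infty/E_0$ be a totally ramified $\Z_p$-extension with layers $E_j$. Let $e_j$ be the absolute ramification index of $E_j$. For all sufficiently large $m$ and all $n\ge m$, the restriction to $\Gamma_{E_n}$ of any character $\Gamma_{E_m}\to\F_p$ has depth $\le3e_m$.
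\end{lem}

\begin{proof}
Put $\beta_j=pe_j/(p-1)$, and let $l_j$ be the break of $E_{j+1}/E_j$. With the normalization $\val(p)=1$, the different of $E_{j+1}/E_j$ has valuation $(l_j+1)/\beta_j$. By \cite[\S3.1, Prop.~5]{Tate}, this tends to $1$. So if $m$ is large, then
\[
l_j\ge\Bigl(1-\frac1{2p}\Bigr)\beta_j\qquad\text{for all }j\ge m .
\]
By \eqref{eq:psi} it follows that
\[
\psi_{E_{m+1}/E_m}(\beta_m)\le\beta_m+(p-1)\frac{\beta_m}{2p}\le\frac32\beta_m .
\]
For $j\ge m+1$ we have $l_j\ge(p-\frac12)\beta_m\ge\frac32\beta_m$, so $\psi_{E_{j+1}/E_j}$ is the identity on $[0,\frac32\beta_m]$. Hence $\psi_{E_n/E_m}(\beta_m)\le\frac32\beta_m\le3e_m$. Every character $\Gamma_{E_m}\to\F_p$ has depth $\le\beta_m$, so the lemma follows from \eqref{eq:herbrand}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r_2\ge1$ be the number of complex places of $K$, and let $h$ bound the $p$-ranks of the class groups of all $K_j$. Every prime above $p$ ramifies in $K_\infty/K$. So there is $m_0$ such that all primes above $p$ are totally ramified in $K_\infty/K_{m_0}$. We identify the primes above $p$ of the fields $K_j$ with $j\ge m_0$, and we denote their number by $s$. Their residue degrees $f_w$ do not depend on $j$, and their ramification indices $e_{j,w}$ satisfy
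\[
p^{j-m_0}\le e_{j,w}\le[K:\Q]\,p^j .
\]
Let $m$ be a large integer, and put
\[
n=\lfloor3m/2\rfloor,\qquad F=K_n,\qquad a=3[K:\Q]\,p^m,\qquad\nu=\frac{2pa}{p-1}.
\]
The implied constants below depend only on $K$ and $p$. Note that
\begin{equation}\label{eq:small}
\frac{\nu+1}{\min_we_{n,w}}=O(p^{m-n})\longrightarrow0\qquad(m\to\infty).
\end{equation}
In particular $\nu<e_{n,w}$ for all $w$ when $m$ is large.

We first count characters. The field $K_m$ has $r_2p^m$ complex places, so it has at least $r_2p^m$ independent $\Z_p$-extensions. They are unramified at all places outside $p$, including the infinite ones \cite[\S13.1]{Was}. Their first layers give a subspace $V\subset\Hom(G(K_m),\F_p)$ of dimension at least $r_2p^m$.

An element of $V$ which is unramified at all $w\mid p$ is unramified everywhere, and such elements form a space of dimension at most $h$. Hence there is a prime $v\mid p$ such that the restriction of $V$ to the inertia group of $K_m$ at $v$ has dimension at least $(r_2p^m-h)/s$. The inertia group of $F$ at $v$ is normal in that of $K_m$, with cyclic quotient. So restricting further to it lowers the dimension by at most $1$.

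We can therefore choose a subspace $W\subset\Hom(G(F),\F_p)$, consisting of restrictions of elements of $V$, which satisfies hypothesis (2) of Theorem~\ref{thm:criterion} and has dimension
\[
d\ge\frac{r_2p^m-h}{s}-1 .
\]
It satisfies hypothesis (1) by Lemma~\ref{lem:absorb}, since $3e_{m,w}\le a$.

Next we count relations. Fix a finite presentation $\cF\to G(K)$ with $r_0$ relators. As $F/K$ is a $p$-extension unramified outside $p$, the group $G(F)$ is an open subgroup of index $p^n$ in $G(K)$. Its preimage in $\cF$ is a finitely generated free pro-$p$ group. In this preimage, the kernel of $\cF\to G(K)$ is normally generated by $r_0p^n$ conjugates of the relators. So we may take
\[
R=r_0p^n+[K:\Q]\,p^n+\sum_w(2+af_w)=O(p^{3m/2}).
\]
Since $d^2$ grows at least like a positive multiple of $p^{2m}$, hypothesis (3) holds for large $m$.

Theorem~\ref{thm:criterion} now gives an infinite extension $L\subset F^{(\nu)}$ with properties (1) and (3). Property (2) holds for large $m$, by Lemma~\ref{lem:rd} and \eqref{eq:small}.

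For the last assertion, fix such an $m$. The field $F^{(\nu)}$ is stable under conjugation over $K$. So it is a Galois pro-$p$ extension of $K$ unramified outside $p$. For large $t$ and each $w\mid p$, the $t$-th ramification subgroup of the corresponding completion of $K$ is contained in $\Gamma_w$. By \eqref{eq:herbrand} it equals $\Gamma_w^{\psi(t)}$, and $\psi(t)>\nu$ for large $t$. Thus $F^{(\nu)}\subset K^{(\nu')}$ for all large $\nu'$. As $L\subset F^{(\nu)}$, the inertia group of $K^{(\nu')}/K$ at the prime below $v$ is an infinite pro-$p$ group.
\end{proof}

To obtain explicit bounds we count the characters of a cyclotomic field directly. For an integer $a\ge0$, put $N(a)=a-\lfloor a/p\rfloor$.

\begin{lem}\label{lem:cyclo}
Let $F=\Q(\zeta_{p^n})$ with $p^n>2$, and assume that $p=2$ or that $p$ is regular. Put $e=[F:\Q]$, and let $1\le a<e$ be an integer. The characters $G(F)\to\F_p$ of depth $\le a$ form a space of dimension at least
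\[
N(a)-N(\lfloor a/2\rfloor)-1 .
\]
Every nonzero character $G(F)\to\F_p$ is ramified at the prime $\fp$ above $p$.
\end{lem}

\begin{proof}
The class number of $F$ is prime to $p$ \cite[Thm.~10.4]{Was}, and $F$ is totally complex. This proves the last assertion.

By class field theory, the characters of depth $\le a$ are the $\F_p$-valued characters of the ray class group modulo $\fp^{a+1}$. As the class number is prime to $p$, they correspond to the $\F_p$-valued characters of
\[
U=(\cO_F/\fp^{a+1})^\times
\]
which vanish on $\cO_F^\times$. Since $a+1\le e$, we have $\cO_F/\fp^{a+1}\simeq\F_p[T]/T^{a+1}$. The group $U/U^p$ therefore has a basis given by the elements $1+T^j$ with $1\le j\le a$ and $p\nmid j$. So it has dimension $N(a)$.

The group $\cO_F^\times$ is generated by the roots of unity and the units of the maximal real subfield $F^+$ \cite[Cor.~4.13]{Was}. The roots of unity contribute at most one dimension to $U/U^p$. The image of $\cO_{F^+}$ in $\cO_F/\fp^{a+1}$ is isomorphic to $\F_p[T]/T^{\lfloor a/2\rfloor+1}$, because $F/F^+$ is quadratic and ramified at $\fp$. So the real units contribute at most $N(\lfloor a/2\rfloor)$ dimensions.
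\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
In both cases $F$ is totally complex, has a single prime $\fp$ above $p$, and has class number prime to $p$. Hence $G(F)$ is a free pro-$p$ group, by Shafarevich's formula for the relation rank \cite[X.7]{NSW}. With $e=[F:\Q]$, we may thus take
\[
R=e+2+a
\]
in Theorem~\ref{thm:criterion}. By Lemma~\ref{lem:cyclo}, the inertia group at $\fp$ surjects onto the Frattini quotient of $G(F)$, and hence onto $G(F)$. So $p$ is totally ramified in $F^{(\nu)}/\Q$. This extension is Galois, because $F/\Q$ is Galois and the definition of $F^{(\nu)}$ is stable under conjugation. It remains to check the numerical conditions, with $W$ the space of all characters of depth $\le a$.

(1) Here $e=2048$ and $\rd(F)=2^{11}$. Take $a=404$, so that $\nu=4a=1616<e$. By Lemma~\ref{lem:cyclo} we have $d\ge202-101-1=100$, while $4R=9816<100^2$. So $F^{(\nu)}$ is infinite. By Lemma~\ref{lem:rd},
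\[
\rd(F^{(\nu)})\le2^{11+1617/2048}<2^{12}.
\]

(2) Here $e=p-1$ and $\rd(F)=p^{(p-2)/(p-1)}$. Take $a=2k$, so that $\nu=2pa/(p-1)$. Since $k<6+\sqrt{4p+29}$, we have
\[
\frac\nu{p-1}<\frac4{\sqrt p}\left(\frac6{\sqrt p}+\sqrt{4+\frac{29}p}\,\right)\left(\frac p{p-1}\right)^2<\frac{11}{\sqrt p}<1 .
\]
For the middle inequality, note that the coefficient of $1/\sqrt p$ is a decreasing function of $p$, and that it is less than $10.6$ at $p=127$. Thus $a<\nu<e$. Lemma~\ref{lem:cyclo} gives $d\ge k-1$, and
\[
(k-1)^2-4R=(k-1)^2-4(p+1+2k)=(k-5)^2-4p-28>0 .
\]
So $F^{(\nu)}$ is infinite. By Lemma~\ref{lem:rd},
\[
\rd(F^{(\nu)})\le p^{\frac{p-2}{p-1}+\frac{\nu+1}{p-1}}=p^{1+\frac\nu{p-1}}<p^{1+11/\sqrt p}.\qedhere
\]
\end{proof}

We have made no attempt to optimize these constants, and the method does not address the following question.

\begin{question}
What is the smallest root discriminant of an infinite pro-$2$ extension of $\Q$ unramified outside $2$?
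\end{question}

\end{document}
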